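\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\PO}{\mathcal{P}_\Omega}
\newcommand{\PT}{\mathcal{P}_T}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\wA}{\widetilde{A}}
\newcommand{\hA}{\widehat{A}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
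\DeclareMathOperator{\lev}{lev}

\title{Optimal Perturbation Bounds for Matrix Completion\\ and Incomplete CUR Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how accurately a low-rank matrix can be recovered from a few of its entries when these carry arbitrary noise. Let $A$ be an $n\times n$ matrix of rank $k$ and coherence $\mu$. We give a polynomial-time method that uses $O(\mu kn\log^5n)$ random entries and whose root-mean-square error over the whole matrix is at most a constant times the root-mean-square noise on the observed entries. The noise may be of any size and may depend on the sample, and no condition number appears. If the noise level is known, the constant can be taken arbitrarily close to $1$, which is optimal. The earlier condition-free bounds of this kind lose a factor $\sqrt n$, or about $k^{3/2}$ with a larger sample. For Gaussian noise, the same method attains the oracle rate at every noise level. We deduce perturbation bounds for CUR decompositions whose columns and rows are only partly observed.
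\end{abstract}

\noindent\textbf{Key words.} CUR Decomposition, Matrix Completion, Matrix Perturbation, Low-Rank Matrix Approximation, Restricted Isometry

\smallskip
\noindent\textbf{AMS subject classifications.} 15A23, 15A83, 65F55, 68W20, 90C22

\section{Introduction}

A low-rank matrix is determined by a small fraction of its entries, and there are two standard ways to choose them. A CUR decomposition reads a few whole columns and rows. Matrix completion \cite{CR} reads entries scattered at random. In both cases the data are in practice of the form $\wA=A+E$, where only $A$ has low rank. The basic question is by how much the reconstruction amplifies $E$.

For CUR decompositions, Hamm and Huang \cite{HH21} gave bounds that hold for arbitrary $E$ and are linear in the noise to first order. With well-chosen columns and rows, their bounds in the Frobenius norm amplify the noise only by a constant. See \cite{CD,Huang,PN} for related estimates. All of these require the chosen columns and rows to be observed in full.

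Much less is known once entries are missing. The classical bound of Cand\`es and Plan \cite{CP} amplifies the noise by a factor of order $\sqrt n$, and Krahmer and St\"oger \cite{KS} showed that a dimensional factor is intrinsic to the geometry of nuclear norm minimization. Later bounds avoid this factor at a price: powers of the rank or condition number, an assumption that the noise is small or random, or an error term that does not vanish with the noise. We show that none of these is necessary.

\subsection{Contributions}

Our main result, Theorem \ref{THM:Main}, is a perturbation bound for matrix completion with the optimal dependence on the noise, at a sample size that is optimal up to logarithmic factors. To the best of our knowledge it is the first such bound for a polynomial-time method. Its features and consequences are as follows.
\begin{itemize}
\item The noise is arbitrary and may be chosen after the sample is drawn. It is amplified by an absolute constant, and by $1+\eps$ if its level is known.
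\item The sample size is linear in the rank and the coherence. Neither it nor the error depends on the singular values of $A$, and no samples are discarded between iterations.
\item For Gaussian noise, the same method attains the oracle rate at every noise level (Corollary \ref{COR:Models}).
\item Random sampling nearly preserves, from below, the distance from $A$ to \emph{every} incoherent matrix of rank $k$ (Corollary \ref{COR:Secant}). This certifies the output of any other algorithm.
\item The first-order terms of the CUR bound in \cite{HH21} control the whole error even when most entries of the chosen columns and rows are missing (Theorem \ref{THM:CUR}).
\end{itemize}

The method solves a sequence of convex least squares problems. Given an estimate within distance $\delta$ of $A$, we build a convex set that contains $A$ by treating each dyadic band of singular values separately. The main point is that, after subtracting $A$ and dividing by $\delta$, all of these sets lie in one fixed set of small entropy. A single random event therefore makes every step halve the error, until the noise level is reached.

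\subsection{Modelling Noise}\label{SEC:Noise}

Suppose that each entry is observed with probability $p$, and let $\PO$ set the unobserved entries to zero. We use two measures of the noise:
\begin{equation}\label{EQ:Measures}
\eta_F(E):=\frac{\|\PO E\|_F}{\sqrt p},\qquad \eta_2(E):=\frac{\sqrt k\,\|\PO E\|_2}{p}.
\end{equation}
The first suits systematic errors. If $E$ is fixed in advance, for instance if it is the tail of the SVD of $\wA$, then $\Ex\,\eta_F(E)^2=\|E\|_F^2$. The second suits random errors, for which it is much smaller. Mixtures of the two are measured by
\[
\nu(E):=\inf\{\eta_F(E')+\eta_2(E''):E=E'+E''\}.
\]

\subsection{Notations}

All matrices are real, and $[n]=\{1,\dots,n\}$. We write $\|\cdot\|_2$, $\|\cdot\|_F$, $\|\cdot\|_*$ and $\|\cdot\|_{\max}$ for the spectral, Frobenius, nuclear and entrywise maximum norms. The trace inner product is $\langle\cdot,\cdot\rangle$, the semidefinite order is $\preceq$, and $M^\dagger$ is the Moore--Penrose pseudoinverse of $M$. The letter $c$ denotes a positive absolute constant that may change from line to line.

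The compact SVD of $A\in\R^{m\times n}$ is $A=W\Sigma V^\top$, and we put $P=WW^\top$ and $Q=VV^\top$. The largest leverage score of $A$ is
\[
\lev(A):=\max\Big\{\max_iP_{ii},\ \max_jQ_{jj}\Big\}.
\]
If $\rank(A)=k$, then $k/\min\{m,n\}\le\lev(A)\le1$. We call $A$ \emph{$\mu$--incoherent} if $P_{ii}\le\mu k/m$ and $Q_{jj}\le\mu k/n$ for all $i,j$. The tangent space at $A$ is the range $T$ of the orthogonal projection
\[
\PT D:=D-(\Id-P)D(\Id-Q).
\]
Every matrix in $T$ has rank at most $2k$.

\subsection{Layout}

Section \ref{SEC:CUR} recalls the facts about CUR decompositions that we need, and Section \ref{SEC:Method} describes the method. The main results are in Section \ref{SEC:Main}. Section \ref{SEC:Refined} specializes them to random columns and rows and compares them with the literature. Sections \ref{SEC:Sets}--\ref{SEC:Proofs} contain the lemmas and proofs, and Section \ref{SEC:Conclusion} has closing comments. Appendix \ref{APP:Table} tabulates the bounds.

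\section{CUR Decompositions and Missing Entries}\label{SEC:CUR}

For $I\subset[m]$ and $J\subset[n]$, let $C=A(:,J)$, $R=A(I,:)$ and $U=A(I,J)$. Let $E_J$, $E_I$ and $E_{I,J}$ be the corresponding submatrices of $E$, and put $W_I=W(I,:)$ and $V_J=V(J,:)$.

\begin{proposition}[\cite{HH20,HH21}]\label{PROP:CUR}
If $\rank(U)=\rank(A)$, then
\[
A=CU^\dagger R,\qquad C=CU^\dagger U,\qquad R=UU^\dagger R.
\]
Moreover, $\|CU^\dagger\|_2=\|W_I^\dagger\|_2$ and $\|U^\dagger R\|_2=\|V_J^\dagger\|_2$.
\end{proposition}

Let $w$ and $v$ be upper bounds for these two norms. It is shown in \cite{HH21} that the rank-truncated CUR approximation of $\wA$ has error at most
\begin{equation}\label{EQ:HH}
w\|E_I\|_F+v\|E_J\|_F+4wv\|E_{I,J}\|_F+(\text{second-order terms}),
\end{equation}
provided that $E_{I,J}$ is small compared with the $k$--th singular value of $U$.

Cai, Huang, Li and Needell \cite{CCS} proposed observing only a random subset of the \emph{cross} $(I\times[n])\cup([m]\times J)$. Observing the whole cross is the CUR setting, and taking $I=[m]$ and $J=[n]$ is ordinary matrix completion. We treat the latter case first and derive the general one from it.

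\section{Approximations from Incomplete Data}\label{SEC:Method}

The method takes as input the observed entries, the sampling rate $p$, the rank $k$, a bound $\beta\in[\lev(A),1]$, and a tolerance $\tau>0$. Let $L\ge1$ be the least integer with $4^L\ge2k/\beta$, and put
\begin{equation}\label{EQ:Scales}
r_\ell:=\frac{2^\ell}{\sqrt k},\qquad \ell=0,\dots,L.
\end{equation}
In particular, $r_L^2\ge2/\beta$.

\begin{definition}\label{DEF:K}
Let $B\in\R^{m\times n}$ and $\delta>0$, and put $s_\ell=\delta r_\ell$. The set $\cK(B,\delta)$ consists of all matrices $Z=Z_0+\dots+Z_L$ with $\|Z-B\|_F\le\delta$ for which there are symmetric matrices $X_\ell,Y_\ell,\Gamma_\ell,\Lambda_\ell$ with the following properties.
\begin{enumerate}[(K1)]
\item For all $\ell$, the matrix $\begin{bmatrix}X_\ell&Z_\ell\\Z_\ell^\top&Y_\ell\end{bmatrix}$ is positive semidefinite.
\item For all $\ell$, the matrices $\Gamma_\ell$ and $\Lambda_\ell$ are positive semidefinite with trace at most $\delta^2$, and
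\[
s_\ell X_\ell\preceq4(BB^\top+\Gamma_\ell),\qquad s_\ell Y_\ell\preceq4(B^\top B+\Lambda_\ell).
\]
\item For $\ell<L$, we have $X_\ell\preceq s_\ell\Id$ and $Y_\ell\preceq s_\ell\Id$, and all diagonal entries of $X_\ell$ and $Y_\ell$ are at most $s_\ell\beta$.
\end{enumerate}
\end{definition}

One should think of $Z_\ell$ as the part of $Z$ whose singular values are near $s_\ell$. Condition (K3) says that this part is incoherent. Condition (K2) says that it may leave the column and row spaces of $B$ only by an amount that decreases as $s_\ell$ grows. The set $\cK(B,\delta)$ is compact and convex, and least squares over it is a semidefinite program of polynomial size.

\begin{algorithm}\label{ALG}
Put $y=\|\PO\wA\|_F/\sqrt p$, and define
\[
B_0=0,\qquad\delta_0=2(y+\tau),\qquad\delta_{t+1}=\max\{\delta_t/2,\tau\}.
\]
For $t=0,1,\dots$, do the following. If $\delta_t=\tau$ or $\cK(B_t,\delta_t)$ is empty, stop and return $\hA=B_t$. Otherwise, choose
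\[
B_{t+1}\in\operatorname*{argmin}_{Z\in\cK(B_t,\delta_t)}\|\PO(Z-\wA)\|_F.
\]
\end{algorithm}

At most $\lceil\log_2(2+2y/\tau)\rceil$ semidefinite programs are solved, all on the same data.

\subsection{Assumptions}

Throughout, $\wA=A+E\in\R^{m\times n}$, where $A$ is a fixed matrix with $\rank(A)=k\ge1$ and $\lev(A)\le\beta\le1$. We fix an integer $N\ge\max\{m,n,2\}$. Unless a cross is specified, $\Omega$ contains each element of $[m]\times[n]$ independently with probability $p$. Nothing is assumed about $E$ or about the nonzero singular values of $A$.

\section{Main Results}\label{SEC:Main}

\subsection{Perturbation Estimates for Uniformly Sampled Entries}\label{SEC:Uniform}

\begin{theorem}\label{THM:Main}
There is an absolute constant $c_0$ with the following property. Let $0<\eps\le1$, and suppose that
\begin{equation}\label{EQ:Rate}
p\ge\min\{1,\ c_0\,\eps^{-4}\beta\log^5N\}.
\end{equation}
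Then, with probability at least $1-N^{-10}$ over $\Omega$, the following holds simultaneously for every noise matrix $E$, every splitting $E=E'+E''$ and every $\tau>0$. Put
\[
\eta:=\max\big\{(1+\eps)\,\eta_F(E'),\ 608\,\eps^{-1}\eta_2(E'')\big\}.
\]
The output of Algorithm \ref{ALG} satisfies
\[
\|A-\hA\|_F\le\begin{cases}\tau&\text{if }\tau\ge\eta,\\ 10\,\eta&\text{if }\tau<\eta.\end{cases}
\]
In particular, taking $\eps=1$,
\begin{equation}\label{EQ:Short}
\|A-\hA\|_F\le\tau+c\,\nu(E).
\end{equation}
\end{theorem}

For a $\mu$--incoherent matrix with $m\le n$, one takes $\beta=\min\{1,\mu k/m\}$. Then $O(\mu kn\log^5n)$ entries suffice in expectation. The tolerance enters only the number of iterations, and only logarithmically, so \eqref{EQ:Short} needs no knowledge of the noise level. If a bound $\eta_F(E)\le\Delta$ is known, the choice $\tau=(1+\eps)\Delta$ gives
\begin{equation}\label{EQ:Sharp}
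\|A-\hA\|_F\le(1+\eps)\Delta.
\end{equation}

\begin{remark}[Optimality]
On the order of $\mu kn\log n$ entries are necessary even without noise \cite{CT}. The constant $1$ in \eqref{EQ:Sharp} cannot be lowered for any estimator. Indeed, let $A_0$ be the all-ones matrix and let $0<t<1$. The two instances $A=(1\pm t)A_0$, $E=\mp tA_0$ give the same data, so any estimator has error at least $t\sqrt{mn}$ on one of them. In both instances $\eta_F(E)=t\sqrt{|\Omega|/p}$, and $|\Omega|/(pmn)\to1$ in probability as $pmn\to\infty$.
\end{remark}

\begin{remark}[Enforcing the rank]
The best rank $k$ approximation $\hA_k$ of $\hA$ satisfies $\|\hA-\hA_k\|_F\le\|\hA-A\|_F$. Thus, in all of our results, the rank can be enforced at the cost of a factor $2$.
\end{remark}

The two noise models of Section \ref{SEC:Noise} give the following bounds.

\begin{corollary}\label{COR:Models}
Let $m\le n=N$, and assume \eqref{EQ:Rate} with $\eps=1$.
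\begin{enumerate}[(i)]
\item If $E$ is fixed before $\Omega$ is drawn, then with probability at least $0.9$,
\[
\|A-\hA\|_F\le\tau+c\,\|E\|_F.
\]
\item If $E$ is independent of $\Omega$ and has independent $\mathrm N(0,\sigma^2)$ entries, then with probability at least $1-3n^{-10}$,
\[
\|A-\hA\|_F\le\tau+c\,\sigma\sqrt{kn/p}.
\]
\end{enumerate}
\end{corollary}

The rate in (ii) is that of least squares by an oracle who knows the tangent space $T$ \cite{CP}. The proof of Theorem \ref{THM:Main} also gives a statement that involves no algorithm.

\begin{corollary}\label{COR:Secant}
On the event of Theorem \ref{THM:Main}, every matrix $B$ with $\rank(B)\le k$ and $\lev(B)\le\beta$ satisfies
\[
\frac1p\|\PO(B-A)\|_F^2\ge\Big(1-\frac\eps4\Big)\|B-A\|_F^2.
\]
\end{corollary}

The difference of two incoherent matrices can be very coherent. Corollary \ref{COR:Secant} therefore does not follow from isometry estimates for incoherent matrices themselves, such as the one in \cite{JMD}.

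\subsection{Perturbation Estimates for Incomplete Columns and Rows}\label{SEC:Cross}

Now suppose that each entry of the cross $(I\times[n])\cup([m]\times J)$ is observed independently with probability $p$, and that nothing else is observed. Let $A$ be $\mu$--incoherent with $\rank(U)=k$. Let $w\ge\|W_I^\dagger\|_2$ and $v\ge\|V_J^\dagger\|_2$, and put
\begin{equation}\label{EQ:BetaCross}
\beta:=\min\Big\{1,\ \mu k\max\Big\{\frac{w^2}m,\frac{v^2}n\Big\}\Big\}.
\end{equation}
Apply Algorithm \ref{ALG}, with this $\beta$ and with tolerance $\tau/(5wv)$, to each of $\wA(:,J)$, $\wA(I,J)$ and $\wA(I,:)$. Call the results $\widehat C$, $\widehat U$ and $\widehat R$, and define
\begin{equation}\label{EQ:Assemble}
\hA:=\widehat X\widehat R,\qquad\widehat X\in\operatorname*{argmin}_{\|X\|_2\le w}\|X\widehat U-\widehat C\|_F.
\end{equation}
Here $\widehat X$ takes the place of $CU^\dagger$.

\begin{theorem}\label{THM:CUR}
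Suppose that $p\ge\min\{1,c_0\beta\log^5N\}$, with $\beta$ as in \eqref{EQ:BetaCross}. With probability at least $1-3N^{-10}$, the approximation \eqref{EQ:Assemble} satisfies, for every $E$,
\[
\|A-\hA\|_F\le\tau+c\,\big(w\,\nu(E_I)+v\,\nu(E_J)+wv\,\nu(E_{I,J})\big).
\]
\end{theorem}

When $p=1$ we have $\nu(\cdot)\le\|\cdot\|_F$, and the right-hand side reduces, up to constants, to $\tau$ plus the first-order part of \eqref{EQ:HH}. The theorem says that this bound survives the loss of most entries. It has no second-order terms and no smallness condition on the noise.

\section{Refined Estimates: Random Columns and Rows}\label{SEC:Refined}

\subsection{Bounds Independent of the Width of the Cross}

For random $I$ and $J$, the factors $w$ and $v$ are cancelled by the small size of the submatrices of $E$.

\begin{corollary}\label{COR:Random}
Let $A$ be $\mu$--incoherent, with $m\le n=N$, and let $100\mu k\log n\le d\le m$. Choose $I$ and $J$ independently and uniformly among the subsets of size $d$. Let
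\[
p\ge\min\{1,\ 2c_0\mu k\log^5n/d\},\qquad w=\sqrt{2m/d},\qquad v=\sqrt{2n/d}.
\]
Then each of the following holds for \eqref{EQ:Assemble} with probability at least $0.9$.
\begin{enumerate}[(i)]
\item If $E$ is fixed in advance, then $\|A-\hA\|_F\le\tau+c\,\|E\|_F$.
\item If $E$ is independent of the sample and has independent $\mathrm N(0,\sigma^2)$ entries, then $\|A-\hA\|_F\le\tau+c\,\sigma\sqrt{kmn/(pd)}$.
\end{enumerate}
\end{corollary}

The expected number of observed entries lies between $pdn$ and $2pdn$. At the smallest admissible $p$ it is $O(\mu kn\log^5n)$ for every $d$. Up to constants, both bounds agree with those of Corollary \ref{COR:Models} for the same number of entries. Thus the guarantees are the same along the whole range from CUR sampling to uniform sampling.

\subsection{Comparison with Previous Results}\label{SEC:Comparison}

We take $m=n$, and write $\kappa$ for the ratio of the largest and smallest nonzero singular values of $A$.

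\emph{Arbitrary noise.} Without noise, nuclear norm minimization succeeds with $O(\mu kn\log^2n)$ entries \cite{Chen}. If $\eta_F(E)\le\Delta$, the error bound of Cand\`es and Plan \cite{CP} for this method is of order $\sqrt n\,\Delta$. Keshavan, Montanari and Oh \cite{KMO} obtain error $O(\kappa^2\eta_2(E))$ for sufficiently small noise, with a sample size that includes a term $\kappa^6\mu^2k^2n$.

The closest condition-free result known to us is that of Kelner, Li, Liu, Sidford and Tian \cite{KLLST}. For incoherent $A$ and fixed $E$ with $\|E\|_F\le\Delta$, they obtain error about $k^{3/2}\Delta$ from about $k^2n$ entries. Theorem \ref{THM:Main} replaces $k^{3/2}$ by a constant and $k^2$ by $k$, and it allows the noise to depend on $\Omega$. Their algorithm is much faster than ours.

\emph{Random noise.} The bounds of Negahban and Wainwright \cite{NW} and of Koltchinskii, Lounici and Tsybakov \cite{KLT} involve a bound on the entries of $A$ alongside $\sigma$. They therefore do not tend to zero with the noise. The max-norm bounds of Foygel and Srebro \cite{FS} have a similar additive term. Chen, Chi, Fan, Ma and Yan \cite{CCFMY} obtain the oracle rate up to powers of $\kappa$. They use on the order of $\kappa^4\mu^2k^2n\log^3n$ entries and assume that the noise is small relative to the smallest nonzero singular value. Corollary \ref{COR:Models}(ii) has none of these restrictions.

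\emph{Incomplete crosses.} The sufficient condition in \cite{CCS} concerns noiseless data and is quadratic in $k$. Corollary \ref{COR:Random} is linear in $k$ and allows arbitrary noise.

\emph{Methods.} Several ingredients of the proof have precedents. The tangent space decomposition comes from \cite{CR}. Refining a convex relaxation with the previous estimate is the idea of reweighting \cite{FHB}, and stagewise treatments of the spectrum appear in \cite{HW,JN}. The max-norm is used in \cite{FS} to obtain sample sizes linear in $k$. Our covering estimate adapts the standard proof of the dual Sudakov inequality \cite{LT}. The passage from covering numbers to an isometry follows work on subsampled Fourier matrices \cite{RV}, in a level-set form similar to \cite{Bourgain,HR}. What is new is the family of sets $\cK(B,\delta)$ and the observation that a single set of small entropy contains all of their normalized errors.

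\section{Useful Properties of the Sets $\cK(B,\delta)$}\label{SEC:Sets}

The lemmas in this section are deterministic. The first shows that the constraints never exclude the target.

\begin{lemma}\label{LEM:Contains}
If $\rank(M)\le k$, $\lev(M)\le\beta$ and $\|M-B\|_F\le\delta$, then $M\in\cK(B,\delta)$.
\end{lemma}

\begin{proof}
Divide the nonzero singular values of $M$ into groups. Group $0$ contains those in $(0,s_0]$. For $0<\ell<L$, group $\ell$ contains those in $(s_{\ell-1},s_\ell]$. Group $L$ contains those exceeding $s_{L-1}$. Let $Z_\ell=W_\ell\Sigma_\ell V_\ell^\top$ be the part of the SVD of $M$ belonging to group $\ell$, and put
\[
X_\ell=W_\ell\Sigma_\ell W_\ell^\top,\qquad Y_\ell=V_\ell\Sigma_\ell V_\ell^\top.
\]
Then (K1) holds. For $\ell<L$, the matrices $X_\ell/s_\ell$ and $Y_\ell/s_\ell$ are dominated by the orthogonal projections onto the column and row spaces of $M$, respectively. This gives (K3).

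It remains to check (K2). For $\ell=0$, take $\Gamma_0=s_0X_0$, whose trace is at most $ks_0^2=\delta^2$. For $\ell\ge1$, every singular value in group $\ell$ exceeds $s_\ell/2$. Hence
\[
s_\ell X_\ell\preceq2MM^\top\preceq4BB^\top+4(M-B)(M-B)^\top,
\]
and we take $\Gamma_\ell=(M-B)(M-B)^\top$. The matrices $\Lambda_\ell$ are obtained in the same way from the transposes.
\end{proof}

For $a,b>0$, let $\cB(a,b)$ be the set of all $m\times n$ products $FG^\top$, of any inner dimension, such that
\[
\|F\|_F^2\le a,\qquad\|G\|_F^2\le a,\qquad\text{every row of $F$ and of $G$ has squared norm at most }b.
\]
Every $D\in\cB(a,b)$ satisfies
\begin{equation}\label{EQ:Bnorms}
\|D\|_*\le a,\qquad\|D\|_{\max}\le\min\{a,b\}\le\sqrt{ab}.
\end{equation}
Let $T_2=\{D\in T:\|D\|_F\le2\}$, and define the Minkowski sum
\begin{equation}\label{EQ:S}
\cS:=T_2+\sum_{\ell=0}^L\cB\big(8/r_\ell,\ 4r_\ell\beta\big).
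\end{equation}
This set depends on $A$, $k$ and $\beta$, but not on $B$, $\delta$, $E$ or $\Omega$. Note that $ab=32\beta$ for each of the sets $\cB(a,b)$ in \eqref{EQ:S}.

\begin{lemma}\label{LEM:Error}
If $\|A-B\|_F\le\delta$ and $Z\in\cK(B,\delta)$, then $(Z-A)/\delta\in\cS$.
\end{lemma}

\begin{proof}
Since $(\Id-P)A=0$,
\[
Z-A=\PT(Z-A)+\sum_{\ell=0}^L(\Id-P)Z_\ell(\Id-Q).
\]
The first term lies in $\delta T_2$, because $\|Z-A\|_F\le2\delta$.

Fix $\ell$. By (K1), there are matrices $F$ and $G$ with $X_\ell=FF^\top$, $Y_\ell=GG^\top$ and $Z_\ell=FG^\top$. The $\ell$--th term of the sum is $F'G'^\top$, where $F'=(\Id-P)F$ and $G'=(\Id-Q)G$. We have $\|(\Id-P)B\|_F=\|(\Id-P)(B-A)\|_F\le\delta$, so (K2) gives
\begin{equation}\label{EQ:Frob}
\|F'\|_F^2=\tr\big((\Id-P)X_\ell(\Id-P)\big)\le\frac4{s_\ell}\big(\|(\Id-P)B\|_F^2+\tr\Gamma_\ell\big)\le\frac{8\delta^2}{s_\ell}.
\end{equation}
If $\ell<L$, then (K3) bounds the rows of $F'$:
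\[
\|e_i^\top F'\|_2\le\|e_i^\top F\|_2+\|Pe_i\|_2\|F\|_2\le2\sqrt{s_\ell\beta}.
\]
If $\ell=L$, the same bound follows from \eqref{EQ:Frob}, because $r_L^2\ge2/\beta$ gives $8\delta^2/s_L\le4s_L\beta$. The matrix $G'$ satisfies the same estimates. Dividing $F'$ and $G'$ by $\sqrt\delta$ shows that $F'G'^\top/\delta\in\cB(8/r_\ell,4r_\ell\beta)$.
\end{proof}

\begin{lemma}\label{LEM:Norms}
Every $D\in\cS$ satisfies $\|D\|_*\le19\sqrt k$ and $\|D\|_{\max}\le6(L+2)\sqrt\beta$.
\end{lemma}

\begin{proof}
For all $i$ and $j$,
\begin{equation}\label{EQ:Tlev}
\|\PT(e_ie_j^\top)\|_F^2=P_{ii}+Q_{jj}-P_{ii}Q_{jj}\le2\beta.
\end{equation}
Thus the entries of a matrix in $T_2$ are at most $\sqrt{8\beta}$ in absolute value. Its nuclear norm is at most $2\sqrt{2k}$, since its rank is at most $2k$. Now apply \eqref{EQ:Bnorms} to the other summands, noting that $\sum_\ell8/r_\ell\le16\sqrt k$ and $\sqrt{32}<6$.
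\end{proof}

\section{Preliminaries from Probability}\label{SEC:Prob}

We use the following standard facts; see \cite{LT,Vershynin}.
\begin{enumerate}[(P1)]
\item If $\xi$ is binomial with mean $\lambda$, then $\Prob(\xi<\lambda-\sqrt{2\lambda t})\le e^{-t}$. Consequently, for every $\alpha\in(0,1)$, we have $\xi\ge(1-\alpha)\lambda-t/\alpha$ with probability at least $1-e^{-t}$.
\item Let $(g_l,h_l)$, $l\in[q]$, be independent copies of a centered jointly Gaussian pair whose two variances are at most $b$. By Bernstein's inequality, for $0<u\le b$,
\[
\Prob\Big(\Big|\frac1q\sum_lg_lh_l-\Ex g_1h_1\Big|>u\Big)\le2\exp(-cqu^2/b^2).
\]
\item Let $g$ be a standard Gaussian vector in a Euclidean space, and let $K=-K$ be a Borel set. Then for every $x$,
\[
\Prob(g-x\in K)=e^{-\|x\|^2/2}\,\Ex\big[\cosh\langle g,x\rangle\,\mathbf 1_{g\in K}\big]\ge e^{-\|x\|^2/2}\,\Prob(g\in K).
\]
\end{enumerate}
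The next two results are needed only for the corollaries.

\begin{theorem}[{\cite[Theorem 3.1]{BvH}}]\label{THM:BvH}
Let $M\in\R^{m\times n}$ have independent $\mathrm N(0,b_{ij}^2)$ entries. Then
\[
\Ex\|M\|_2\le c\Big(\max_i\Big(\sum_jb_{ij}^2\Big)^{1/2}+\max_j\Big(\sum_ib_{ij}^2\Big)^{1/2}+\max_{i,j}|b_{ij}|\sqrt{\log\min\{m,n\}}\Big).
\]
\end{theorem}

\begin{theorem}[{Matrix Chernoff bound \cite{Tropp}}]\label{THM:Tropp}
Let $W\in\R^{m\times k}$ have orthonormal columns and squared row norms at most $\mu k/m$. If $I$ is a uniformly random subset of $[m]$ of size $d$, then $W_I^\top W_I\succeq\frac d{2m}\Id$ with probability at least $1-ke^{-d/(8\mu k)}$.
\end{theorem}

\section{Proofs}\label{SEC:Proofs}

\subsection{The Entropy of $\cS$}

To cover a set, we exhibit one random matrix that has a reasonable chance of being close to each of its points.

\begin{lemma}\label{LEM:SmallBall}
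Let $u>0$.
\begin{enumerate}[(i)]
\item There is a random matrix $\Xi$ such that, for all $D\in T_2$,
\[
\Prob(\|\Xi-D\|_{\max}\le u)\ge\exp(-c\beta\log N/u^2).
\]
\item For $a,b>0$, there is a random matrix $\Xi$ such that, for all $D\in\cB(a,b)$,
\[
\Prob(\|\Xi-D\|_{\max}\le u)\ge\exp(-c\,ab\log N/u^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $u^2\ge8\beta$, take $\Xi=0$. Otherwise, let $\Xi=\rho g$, where $g$ is a standard Gaussian vector in $T$ and $\rho^2=u^2/(4\beta\log(4N^2))$. By \eqref{EQ:Tlev}, each entry of $\Xi$ has variance at most $2\beta\rho^2$. A union bound gives $\Prob(\|\Xi\|_{\max}\le u)\ge1/2$. By (P3), the probability in question is at least $\frac12\exp(-2/\rho^2)$. The factor $\frac12$ is absorbed into the exponent because $u^2<8\beta$.

(ii) If $u\ge\min\{a,b\}$, take $\Xi=0$. Otherwise, $u<b$ and $u^2<ab$. Let $q=\lceil c_1b^2\log N/u^2\rceil$, where $c_1$ is a large absolute constant. Let $\Xi=\Phi\Psi^\top$, where $\Phi\in\R^{m\times q}$ and $\Psi\in\R^{n\times q}$ are independent and have independent $\mathrm N(0,b/q)$ entries.

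Fix $D=FG^\top\in\cB(a,b)$. We first reduce the inner dimension to $q$. Let $\Pi$ have $q$ columns and independent $\mathrm N(0,1/q)$ entries. Apply (P2) to all pairs of rows taken from $F$ and $G$, including equal pairs. With probability at least $3/4$, right multiplication by $\Pi$ changes each of their inner products by at most $u/4$. By Markov's inequality, $\|F\Pi\|_F^2+\|G\Pi\|_F^2\le4a$ with probability at least $1/2$. We may therefore fix a realization such that $F_1=F\Pi$ and $G_1=G\Pi$ satisfy
\[
\|F_1G_1^\top-D\|_{\max}\le u/4,\qquad\|F_1\|_F^2+\|G_1\|_F^2\le4a,
\]
and all rows of $F_1$ and $G_1$ have squared norm at most $2b$.

Let $K$ be the set of pairs $(\Phi',\Psi')$ for which all entries of $\Phi'G_1^\top$, $F_1\Psi'^\top$ and $\Phi'\Psi'^\top$ are at most $u/4$ in absolute value. Then $K=-K$. The entries of $\Phi G_1^\top$ and $F_1\Psi^\top$ are centered Gaussian with variance at most $2b^2/q$, and (P2) applies to the entries of $\Phi\Psi^\top$. Hence $\Prob((\Phi,\Psi)\in K)\ge1/2$ if $c_1$ is large enough.

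If $(\Phi-F_1,\Psi-G_1)\in K$, then expanding the product gives $\|\Phi\Psi^\top-F_1G_1^\top\|_{\max}\le3u/4$, and so $\|\Xi-D\|_{\max}\le u$. By (P3), this event has probability at least
\[
\frac12\exp\Big(-\frac q{2b}\big(\|F_1\|_F^2+\|G_1\|_F^2\big)\Big)\ge\frac12\exp\Big(-\frac{2aq}b\Big)\ge\exp\Big(-\frac{c\,ab\log N}{u^2}\Big).
\]
The last step uses $u<b$ to absorb the rounding in $q$, and $u^2<ab$ to absorb the factor $\frac12$.
\end{proof}

\begin{proposition}\label{PROP:Entropy}
For every $u>0$, the set $\cS$ has a $u$--net in $\|\cdot\|_{\max}$ of cardinality at most $\exp(H/u^2)$, where $H=c\beta\log^4N$.
\end{proposition}

\begin{proof}
Since $k/\beta\le N$, we have $L+2\le c\log N$. Apply Lemma \ref{LEM:SmallBall}, with accuracy $u/(2L+4)$, to each of the $L+2$ summands in \eqref{EQ:S}. Take the resulting random matrices to be independent, and let $\Xi$ be their sum. Since $ab=32\beta$ in every summand, each $D\in\cS$ satisfies
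\[
\Prob(\|\Xi-D\|_{\max}\le u/2)\ge\exp\big(-c(L+2)^3\beta\log N/u^2\big)\ge\exp(-H/u^2).
\]
These events are disjoint for points at mutual distance greater than $u$. A set of such points therefore has at most $\exp(H/u^2)$ elements, and a maximal one is a $u$--net.
\end{proof}

\subsection{A Lower Isometry on $\cS$}

\begin{proposition}\label{PROP:Isometry}
Assume \eqref{EQ:Rate}, and put $\theta=\eps/8$. With probability at least $1-N^{-10}$,
\begin{equation}\label{EQ:Isometry}
\frac1p\|\PO D\|_F^2\ge(1-\theta)\|D\|_F^2-\theta\qquad\text{for all }D\in\cS.
\end{equation}
\end{proposition}

\begin{proof}
The claim is trivial for $p=1$, so let $p<1$. Since $\beta\ge1/N$, condition \eqref{EQ:Rate} then forces $\theta\ge1/N$ if $c_0$ is large. Put
\[
\alpha=\theta/8,\qquad u_j=(1+\alpha)^j\,\frac{\sqrt\theta}{2N}\quad(j\ge0),\qquad u_*=6(L+2)\sqrt\beta.
\]
By Lemma \ref{LEM:Norms}, $u_*$ bounds all entries of all matrices in $\cS$. Let $h$ be the largest index with $u_h\le u_*$. Then $1\le h\le c\theta^{-1}\log N$.

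For $j\in[h]$, let $\cN_j$ be an $\alpha u_j$--net of $\cS$ as in Proposition \ref{PROP:Entropy}, and put
\[
t_j=\frac H{\alpha^2u_j^2}+\log(hN^{10}).
\]
For $D'\in\cN_j$, let $S_j(D')$ be the set of positions where the entry of $D'$ is at least $(1+\alpha)u_j$ in absolute value. By (P1) and a union bound, with probability at least $1-N^{-10}$,
\begin{equation}\label{EQ:Counts}
|\Omega\cap S_j(D')|\ge(1-\alpha)p\,|S_j(D')|-t_j/\alpha\qquad\text{for all }j\in[h]\text{ and }D'\in\cN_j.
\end{equation}

Assume \eqref{EQ:Counts}, and fix $D\in\cS$. Let $f(u)$ be the number of entries of $D$ of absolute value at least $u$, and let $f_\Omega(u)$ be the number of these that lie in $\Omega$. Choose $D'\in\cN_j$ within distance $\alpha u_j$ of $D$. Every entry of $D$ of absolute value at least $u_{j+2}$ lies in $S_j(D')$, and every entry of $D$ in $S_j(D')$ has absolute value at least $u_j$. Hence
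\begin{equation}\label{EQ:Levels}
f_\Omega(u_j)\ge(1-\alpha)p\,f(u_{j+2})-t_j/\alpha.
\end{equation}
Let $\omega_j=u_j^2-u_{j-1}^2$, so that $\omega_j\le2\alpha u_j^2$. For $0\le x\le u_*$, telescoping gives
\[
\sum_{j=1}^h\omega_j\mathbf 1_{x\ge u_j}\le x^2,\qquad\sum_{j=1}^h\omega_j\mathbf 1_{x\ge u_{j+2}}\ge(1+\alpha)^{-6}x^2-u_0^2.
\]
Multiply \eqref{EQ:Levels} by $\omega_j/p$ and sum over $j$. This yields
\[
\frac1p\|\PO D\|_F^2\ge\frac{1-\alpha}{(1+\alpha)^6}\|D\|_F^2-mn\,u_0^2-\frac2p\sum_{j=1}^hu_j^2t_j.
\]
The coefficient of $\|D\|_F^2$ is at least $1-7\alpha\ge1-\theta$, and $mn\,u_0^2\le\theta/4$. Finally,
\[
\frac2p\sum_{j=1}^hu_j^2t_j\le\frac{2h}p\Big(\frac H{\alpha^2}+u_*^2\log(hN^{10})\Big)\le\frac{c\beta\log^5N}{\theta^3p},
\]
which is at most $\theta/2$ if $c_0$ is large enough.
\end{proof}

\subsection{Proofs for Section \ref{SEC:Uniform}}

From now on we work on the event \eqref{EQ:Isometry}. Fix a splitting $E=E'+E''$, abbreviate $\eta_F=\eta_F(E')$ and $\eta_2=\eta_2(E'')$, and let $\eta$ be as in Theorem \ref{THM:Main}. By the Cauchy--Schwarz inequality and the duality of the spectral and nuclear norms, every matrix $D$ satisfies
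\begin{equation}\label{EQ:Noise}
\frac1p|\langle\PO E,D\rangle|\le\eta_F\,\frac{\|\PO D\|_F}{\sqrt p}+\eta_2\,\frac{\|D\|_*}{\sqrt k}.
\end{equation}

\begin{lemma}\label{LEM:Step}
Suppose that $\|A-B\|_F\le\delta$. Then $\cK(B,\delta)$ is nonempty, and every minimizer $Z$ of $\|\PO(Z-\wA)\|_F$ over it satisfies
\[
\|Z-A\|_F\le\max\{\delta/2,\ \eta\}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:Contains}, $A\in\cK(B,\delta)$. Put $D=Z-A$, $x=\|\PO D\|_F/\sqrt p$ and $\delta'=\max\{\delta/2,\eta\}$. Since $\cK(B,\delta)$ is convex, the optimality of $Z$ gives $\langle\PO(\wA-Z),A-Z\rangle\le0$, that is,
\[
x^2\le\frac1p\langle\PO E,D\rangle.
\]
By Lemma \ref{LEM:Error}, $D/\delta\in\cS$, so $\|D\|_*\le19\sqrt k\,\delta$ by Lemma \ref{LEM:Norms}. Thus \eqref{EQ:Noise} gives $x^2\le\eta_Fx+19\delta\eta_2$, and therefore $x^2\le\eta_F^2+38\delta\eta_2$.

Now apply \eqref{EQ:Isometry} to $D/\delta$. Using $\delta\le2\delta'$, $\eta\le\delta'$ and $\theta=\eps/8$, we obtain
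\[
\Big(1-\frac\eps8\Big)\|D\|_F^2\le\eta_F^2+38\delta\eta_2+\frac\eps8\delta^2\le\Big(\frac1{(1+\eps)^2}+\frac\eps8+\frac\eps2\Big)\delta'^2.
\]
Since $(1+\eps)^{-2}\le1-3\eps/4$ for $0\le\eps\le1$, the right-hand side is at most $(1-\eps/8)\delta'^2$.
\end{proof}

\begin{lemma}\label{LEM:Start}
With $y=\|\PO\wA\|_F/\sqrt p$, we have $\|A\|_F\le1.2\,y+1.3\,\eta$.
\end{lemma}

\begin{proof}
Let $x=\|\PO A\|_F/\sqrt p$. Since $A/\|A\|_F\in T_2\subset\cS$, inequality \eqref{EQ:Isometry} gives $x^2\ge\frac34\|A\|_F^2$. Hence $\|A\|_F\le1.2x$. By \eqref{EQ:Noise} and $\|A\|_*\le\sqrt k\|A\|_F$,
\[
x^2=\frac1p\langle\PO\wA,A\rangle-\frac1p\langle\PO E,A\rangle\le yx+\eta_Fx+1.2\,\eta_2x.
\]
Divide by $x$, and use $\eta_F\le\eta$ and $\eta_2\le\eta/608$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:Main}]
Suppose first that $\tau\ge\eta$. By Lemma \ref{LEM:Start}, $\|A-B_0\|_F\le\delta_0$. By Lemma \ref{LEM:Step} and induction, the algorithm never meets an empty set, and $\|A-B_t\|_F\le\delta_t$ for all $t$. It stops when $\delta_t=\tau$, which proves the first bound.

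Now suppose that $\tau<\eta$. Step $t$ moves the iterate by at most $\delta_t$, and the radii of the executed steps halve each time. Hence every computed iterate satisfies
\begin{equation}\label{EQ:Drift}
\|\hA-B_t\|_F\le2\delta_t.
\end{equation}

If $\delta_0<\|A\|_F$, then $y<\|A\|_F/2$, and Lemma \ref{LEM:Start} gives $\|A\|_F\le3.25\,\eta$. By \eqref{EQ:Drift} with $t=0$,
\[
\|A-\hA\|_F\le\|A\|_F+2\delta_0\le3\|A\|_F\le10\,\eta.
\]

If $\delta_0\ge\|A\|_F$, let $t$ be the first index with $\delta_{t+1}<\eta$. Lemma \ref{LEM:Step} and induction show that $B_t$ is computed and that $\|A-B_t\|_F\le\delta_t$. Since $\delta_t\le2\delta_{t+1}<2\eta$, inequality \eqref{EQ:Drift} gives $\|A-\hA\|_F\le3\delta_t\le6\eta$.

The event \eqref{EQ:Isometry} does not involve $E$, the splitting or $\tau$, so these bounds hold for all of them at once. Taking $\eps=1$ and the infimum over splittings gives \eqref{EQ:Short}.
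\end{proof}

\begin{remark}[Inexact solutions]
Exact minimizers are not needed. Double the bound on $\|Z-B\|_F$, the trace bounds in (K2) and the bounds in (K3). This changes only the absolute constants in \eqref{EQ:S} and \eqref{EQ:Drift}. Whenever $\cK(B,\delta)$ is nonempty, adding small multiples of the identity to $X_\ell,Y_\ell,\Gamma_\ell,\Lambda_\ell$ shows that the relaxed feasible region contains a ball of radius at least $1/\mathrm{poly}(N)$, after scaling to $\delta=1$. The ellipsoid method then finds, in polynomial time, a feasible point whose squared objective is within $p(c\eps\delta)^2$ of the minimum. By convexity, such a point is within $c\eps\delta\sqrt p$ of a minimizer on $\Omega$. For small $c$, this error is absorbed in Lemma \ref{LEM:Step} by taking $\theta=\eps/16$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{COR:Models}]
For (i), use $\nu(E)\le\eta_F(E)$, the identity $\Ex\,\eta_F(E)^2=\|E\|_F^2$, and Markov's inequality.

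For (ii), consider any $m'\times n'$ Gaussian noise matrix $E$, with $m',n'\le N$. Put $n''=\max\{m',n'\}$, and suppose that $pn''\ge\log N$. By Chernoff's bound, with probability at least $1-N^{-10}$, every row and column contains at most $cpn''$ observed entries. Condition on such an $\Omega$. Theorem \ref{THM:BvH} and Gaussian concentration then give $\|\PO E\|_2\le c\sigma\sqrt{pn''}$ with probability at least $1-N^{-10}$. Thus, with probability at least $1-2N^{-10}$,
\begin{equation}\label{EQ:Gauss}
\nu(E)\le\eta_2(E)\le c\,\sigma\sqrt{kn''/p}.
\end{equation}
In the present case $n''=n=N$, and $pn\ge\log n$ follows from \eqref{EQ:Rate}. Now apply \eqref{EQ:Short}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:Secant}]
We may assume that $\delta=\|B-A\|_F>0$. Lemma \ref{LEM:Contains} with $M=B$ gives $B\in\cK(B,\delta)$, so $(B-A)/\delta\in\cS$ by Lemma \ref{LEM:Error}. This matrix has Frobenius norm $1$, and the claim follows from \eqref{EQ:Isometry}.
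\end{proof}

\subsection{Proofs for Sections \ref{SEC:Cross} and \ref{SEC:Refined}}

\begin{proof}[Proof of Theorem \ref{THM:CUR}]
We have $C=W\Sigma V_J^\top$, $R=W_I\Sigma V^\top$ and $U=W_I\Sigma V_J^\top$, and all three have rank $k$. The orthogonal projection onto the range of $W_I$ is $W_I(W_I^\top W_I)^{-1}W_I^\top$, whose diagonal entries are at most $w^2\mu k/m$. The corresponding bound for $V_J$ is $v^2\mu k/n$. Since $w,v\ge1$, the quantities $\lev(C)$, $\lev(R)$ and $\lev(U)$ are all at most the $\beta$ of \eqref{EQ:BetaCross}.

Within each of the three blocks, the entries are observed independently with probability $p$. Let $e_C$, $e_R$ and $e_U$ be the Frobenius errors of $\widehat C$, $\widehat R$ and $\widehat U$. By \eqref{EQ:Short} and a union bound, with probability at least $1-3N^{-10}$ and for every $E$,
\begin{equation}\label{EQ:Three}
e_C\le\frac\tau{5wv}+c\,\nu(E_J),\qquad e_R\le\frac\tau{5wv}+c\,\nu(E_I),\qquad e_U\le\frac\tau{5wv}+c\,\nu(E_{I,J}).
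\end{equation}

By Proposition \ref{PROP:CUR}, the matrix $CU^\dagger$ is feasible in \eqref{EQ:Assemble} and satisfies $CU^\dagger U=C$. Hence $\|\widehat X\widehat U-\widehat C\|_F\le we_U+e_C$, and therefore
\[
\|\widehat XU-C\|_F\le2we_U+2e_C.
\]
Proposition \ref{PROP:CUR} also gives the identity
\[
\widehat X\widehat R-A=\widehat X(\widehat R-R)+(\widehat XU-C)U^\dagger R.
\]
It follows that $\|A-\hA\|_F\le we_R+2ve_C+2wv\,e_U$. Substituting \eqref{EQ:Three} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:Random}]
By Theorem \ref{THM:Tropp}, except with probability $2ke^{-d/(8\mu k)}\le2n^{-11}$, the matrices $W_I$ and $V_J$ have rank $k$ and satisfy $\|W_I^\dagger\|_2\le w$ and $\|V_J^\dagger\|_2\le v$. In that case $\rank(U)=k$, the number in \eqref{EQ:BetaCross} is at most $2\mu k/d$, and Theorem \ref{THM:CUR} applies.

For (i), averaging over $I$, $J$ and $\Omega$ gives
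\[
\Ex\,\eta_F(E_I)^2=\frac dm\|E\|_F^2,\qquad\Ex\,\eta_F(E_J)^2=\frac dn\|E\|_F^2,\qquad\Ex\,\eta_F(E_{I,J})^2=\frac{d^2}{mn}\|E\|_F^2.
\]
Thus $w\nu(E_I)+v\nu(E_J)+wv\nu(E_{I,J})$ has expectation at most $5\|E\|_F$. By Markov's inequality, it is at most $100\|E\|_F$ with probability at least $0.95$.

For (ii), note that $pd\ge\log n$, and apply \eqref{EQ:Gauss} to the three blocks, with $n''=n$, $m$ and $d$, respectively. Each of the three terms in Theorem \ref{THM:CUR} is then at most $c\sigma\sqrt{kmn/(pd)}$. In both cases, the failure probabilities sum to less than $0.1$.
\end{proof}

\section{Conclusion and Final Comments}\label{SEC:Conclusion}

An incoherent low-rank matrix can be recovered from a nearly minimal number of noisy entries, in polynomial time, with only a constant amplification of the noise. This holds for every spectrum and every noise matrix, whether the entries are spread over the whole matrix or confined to a few random columns and rows.

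Three limitations remain. First, the sample size contains $\log^5n$, whereas the lower bound contains a single logarithm. Second, Algorithm \ref{ALG} solves large semidefinite programs and is not meant to be practical. It would be useful to obtain the same guarantee with a running time like that of \cite{KLLST}. By Corollary \ref{COR:Secant}, it is enough for this purpose to find any incoherent rank $k$ matrix that fits the observed entries to within the noise level. Third, we measure the error only in the Frobenius norm, while the bounds of \cite{HH21} for complete columns and rows hold in all Schatten norms.

\appendix
\section{Table of Inequalities}\label{APP:Table}

\begin{table}[h!]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|c|c|}
\hline
\textbf{Source} & \textbf{Noise} & \textbf{Entries} & \textbf{Bound on $\|A-\hA\|_F$}\\\hline\hline
\cite{CP} & arbitrary, $\eta_F\le\Delta$ & as for exact recovery & $\sqrt n\,\Delta$\\\hline
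\cite{KMO} & arbitrary, small & $\kappa^6k^2n$ & $\kappa^2\eta_2$\\\hline
\cite{KLLST} & fixed, $\|E\|_F\le\Delta$ & $k^{2+o(1)}n$ & $k^{3/2+o(1)}\Delta$\\\hline
\cite{CCFMY} & Gaussian, small & $\kappa^4k^2n$ & $\mathrm{poly}(\kappa)\,\sigma\sqrt{kn/p}$\\\hline\hline
Theorem \ref{THM:Main} & arbitrary & $kn$ & $\min\{\eta_F,\eta_2\}$\\\hline
Theorem \ref{THM:Main} & arbitrary, $\eta_F\le\Delta$ & $\eps^{-4}kn$ & $(1+\eps)\Delta$\\\hline
Corollaries \ref{COR:Models}, \ref{COR:Random} & fixed & $kn$ & $\|E\|_F$\\\hline
Corollary \ref{COR:Models} & Gaussian & $kn$ & $\sigma\sqrt{kn/p}$\\\hline
\end{tabular}
\caption{Bounds for $n\times n$ matrices of bounded coherence. Logarithmic factors are omitted from the sample sizes. Absolute constants and the tolerance $\tau$ are omitted from the errors, except in the bound $(1+\eps)\Delta$, which holds as written.}
\end{table}

\end{document}
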